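# Near-maximal power loss in Mizohata–Takeuchi estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carbery, Iliopoulou and Wang proved the Mizohata–Takeuchi estimate on a ball of radius $R$ in $\mathbb R^n$, with lines normal to the support of the data, up to a loss $R^{1-2/(n+1)+\varepsilon}$. For the sphere and the paraboloid, the best known lower bound on this loss was a small power of $R$ that does not grow with $n$. We prove that the loss is at least $R^{1-C(\log n)^3/n}$ for both surfaces. We also obtain a loss $R^{1-\varepsilon}$ on every smooth hypersurface with enough nonzero principal curvatures. When all lines are allowed, we obtain the exponent $1/3-o(1)$.

## 1. Introduction

Write $e(z)=e^{2\pi iz}$. For a compact hypersurface $\Sigma\subset\mathbb R^n$ let $\mathcal Eg(x)=\int_\Sigma g(\xi)e(x\cdot\xi)\,dS(\xi)$. The Mizohata–Takeuchi problem asks for the best constant $A$ in

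$$\int_{B_R}|\mathcal Eg|^2w\le A\,\Big(\sup_\ell\int_\ell w\Big)\|g\|_{L^2(\Sigma)}^2\qquad(w\ge0).$$

It has two standard forms.

* Let $\mathcal N_\Sigma(R)$ be the best constant when $\ell$ ranges over lines parallel to a normal of $\Sigma$ at some point of $\operatorname{supp}g$. This is the form studied by Bennett, Kovač, Nakamura and Oliveira [BKNO]. It is a lower bound for the constant in Stein's conjectured weighted extension inequality.
* Let $\mathcal C_\Sigma(R)$ be the best constant when $\ell$ ranges over all lines.

Clearly $\mathcal C_\Sigma\le\mathcal N_\Sigma$. The trivial upper bound is $O(R)$, and the conjectured bound was $O_\varepsilon(R^\varepsilon)$.

### Previous results

For strictly convex $C^2$ hypersurfaces with nonvanishing curvature, Carbery, Iliopoulou and Wang [CIW, Theorem 1.2] proved

$$\mathcal N_\Sigma(R)\lesssim_\varepsilon R^{1-\frac2{n+1}+\varepsilon}.\tag{1}$$

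Cairo [Ca] showed that $\mathcal C_\Sigma(R)\gtrsim\log R$. For the paraboloid, [BKNO] obtained a loss of $n-1$ logarithms. Cairo and Zhang [CZ] constructed a dense family of $C^k$ hypersurfaces with $\mathcal C_\Sigma(R)\gtrsim R^{(n-1)/(n-1+k)-\varepsilon}$; see also Fenves [Fe]. Their method perturbs the surface, so it does not apply to a prescribed one.

For prescribed surfaces, including the sphere and the paraboloid, the best result is due to Cairo, Fenves, Kovač, Oliveira, Zakharov and Zhang [CFKOZZ]. They proved $\mathcal C_\Sigma(R)\gtrsim R^\alpha$, where $0<\alpha\ll1$ is independent of the dimension. This left almost the whole range of exponents between $0$ and $1$ open.

### New results

Put $\varepsilon_n=C(\log n)^3/n$, where $C$ is a sufficiently large absolute constant.

**Theorem 1.** *Let $\Sigma\subset\mathbb R^n$ be the unit sphere or the paraboloid $\{(\xi,|\xi|^2):\xi\in[-1,1]^{n-1}\}$. For all sufficiently large $R$,*

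$$\mathcal N_\Sigma(R)\ge R^{1-\varepsilon_n}.$$

*For the paraboloid, all velocities may be allowed. There are $g\ne0$ and a set $W\subset B_R$ of positive measure such that*

$$\int_W|\mathcal Eg|^2\ge R^{1-\varepsilon_n}\,\|g\|_2^2\sup_{x,v\in\mathbb R^{n-1}}\big|\{t:(x+tv,t)\in W\}\big|.$$

Together with (1), this shows that the optimal exponent for both surfaces is

$$1-n^{-1+o(1)}\qquad(n\to\infty).$$

So the saving over the trivial exponent in (1) is optimal up to a factor $O(\log^3n)$. In the notation of [BKNO], frequencies of size $\Lambda$ and unit time correspond to $R\approx\Lambda^2$. Theorem 1 therefore gives $\mathfrak S_{\mathbb R^d}(\Lambda)\ge\mathfrak M_{\mathbb R^d}(\Lambda)\gtrsim_d\Lambda^{2-2\varepsilon_{d+1}}$, in place of their $(\log\Lambda)^d$.

The phenomenon is not confined to quadrics.

**Theorem 2.** *For every $\varepsilon>0$ there is $\varrho(\varepsilon)$ with the following property. If $\Sigma$ is a $C^\infty$ hypersurface whose second fundamental form has rank at least $\varrho(\varepsilon)$ at some interior point, then $\mathcal N_\Sigma(R)\ge R^{1-\varepsilon}$ for all sufficiently large $R$.*

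**Theorem 3.** *If $\Sigma$ is a $C^3$ hypersurface whose second fundamental form has rank $d\ge2$ at some interior point, then $\mathcal C_\Sigma(R)\ge R^{1/3-\varepsilon_d}$ for all sufficiently large $R$.*

These are results about high dimensions. They do not determine the exact exponent in any fixed dimension, and we do not know whether $1/3$ can be improved in Theorem 3. By enlarging $C$, it suffices to prove Theorems 1 and 3 when $n$ and $d$ exceed an absolute constant.

### Method

As in [CFKOZZ], which builds on the disproof of the unit distance conjecture (see [A+]), we amplify a constant gain using number fields of large degree and bounded root discriminant. The task here is to make the gain almost as large as the scale.

For the paraboloid in $\mathbb R^{d+1}$, we attach a different prime to each spatial coordinate. There is a set of times at which the wave in every coordinate reproduces a Schrödinger evolution over a finite ring. The gains from the $d$ coordinates multiply, while the sparsity of this common set of times is paid for only once.

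The time interval must be far shorter than the common period of these evolutions, so we cannot use equidistribution along lines. Instead we group the residue fields at random, put a random wave on each group, and take a union bound over all lines. This step is Proposition 4.

The grouping resembles a device from coding theory [AEL]. We also use the pinning argument of [Mo, RT], the tower-cutting method of [HMR], and a version of the comb encoding of [GKP].

## 2. A function whose mass avoids many codes

Let $G=G_1\times\dots\times G_m$ be a product of finite abelian groups. We call the indices $i\in[m]$ *sites*. A *code* is a subset of $G$ in which any two distinct elements agree at no more than $10^{-4}m$ sites.

**Proposition 4.** *Fix integers $r\ge2000$ and $Q\ge2$, and put $s=\lceil4\log_2r\rceil$. There is $M=M(r,Q)$ with the following property.*

*Let $m\ge s$ and $N=\lfloor m/s\rfloor$. Suppose that $|G_i|\le Q$ and that $V_i$ is a nonempty set of characters of $G_i$ with*

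$$\Big|\frac1{|V_i|}\sum_{\chi\in V_i}\chi(z)\Big|\le\frac14\qquad(0\ne z\in G_i).\tag{2}$$

*Let $\mathscr S$ be a family of at most $e^{rN/100}$ codes, each of size at most $e^{N/100}$. Let $\nu$ be a probability measure on $G$. Then there are a nonzero $F\in\operatorname{span}(V_1\times\dots\times V_m)$ and a set $\Omega\subset G$ such that*

$$\int_{G\setminus\Omega}|F|^2\,d\nu\le\frac{C_1}N\cdot\frac1{|G|}\sum_{z\in G}|F(z)|^2,\qquad |S\cap\Omega|\le M\quad(S\in\mathscr S).$$

*Here $C_1$ is absolute.*

Let $\kappa(a,b)=1$ if $a=b$, and $\kappa(a,b)=1/4$ otherwise. For a permutation $\pi$ of $[r]$, let $|\pi|$ be $r$ minus the number of its cycles. Given $(z^1,\dots,z^r)\in G^r$, put

$$\kappa_i(\pi)=\prod_{j=1}^r\kappa\big(z^j_i,z_i^{\pi(j)}\big).$$

Call the tuple *generic* if there is $I\subset[m]$ with $|I|\ge0.995m$ such that

$$\frac1{|I|}\sum_{i\in I}\kappa_i(\pi)\le2^{-|\pi|}\qquad\text{for every }\pi.\tag{3}$$

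**Lemma 5.** *There is $M=M(r,Q)$ such that every code with at least $M$ elements contains a generic tuple.*

*Proof.* Let $j_0=j_0(r,Q)$ be a large integer and let $M=4\cdot10^4Q^{j_0}$. Let $z$ be uniform on a code $S$ with $|S|\ge M$. Let $i_1,i_2,\dots$ be independent uniform sites, and consider the averaged conditional entropies

$$\mathbb H_j=\mathbb E_{i_1,\dots,i_{j+1}}\,\mathbb H\big(z_{i_{j+1}}\mid z_{i_1},\dots,z_{i_j}\big)\in[0,\log Q].$$

The difference $\mathbb H_j-\mathbb H_{j+1}$ is the average mutual information of two independently chosen coordinates, conditional on $z_{i_1},\dots,z_{i_j}$. For some $j<j_0$ it is at most $(\log Q)/j_0$.

Conditioning on these $j$ sites and their values makes $z$ uniform on a random subset $S'\subset S$. The probability that $|S'|<|S|/(4Q^{j_0})$ is at most $1/4$. By Markov's inequality, the probability that the average mutual information on $S'$ exceeds $2(\log Q)/j_0$ is at most $1/2$. Fix $S'$ for which neither event occurs, so that $|S'|\ge10^4$.

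Let $\mu_i$ and $\mu_{ii'}$ be the one-site and two-site marginals of the uniform measure on $S'$. Pinsker's and Jensen's inequalities give

$$\frac1{m^2}\sum_{i,i'}d_{TV}(\mu_{ii'},\mu_i\otimes\mu_{i'})\le\delta:=\sqrt{(\log Q)/j_0}.\tag{4}$$

Two independent elements of $S'$ agree at a random site with probability at most $10^{-4}+1/|S'|\le2\cdot10^{-4}$. If $\mu_i$ has an atom of mass greater than $1/5$, they agree at site $i$ with probability greater than $1/25$. Hence the set $I$ of sites with no such atom satisfies $|I|\ge0.995m$.

Choose $z^1,\dots,z^r$ independently and uniformly from $S'$. For $i\in I$ and fixed $a$, we have $\mathbb E\kappa(a,z^j_i)\le\frac15+\frac45\cdot\frac14=\frac25$. Delete one factor from each cycle of $\pi$ and integrate successively along the remaining paths. This gives $\mathbb E\kappa_i(\pi)\le(2/5)^{|\pi|}$.

The covariance of $\kappa_i(\pi)$ and $\kappa_{i'}(\pi)$ is at most $r\,d_{TV}(\mu_{ii'},\mu_i\otimes\mu_{i'})$. By (4), the left side of (3) has variance at most $2r\delta$.

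Inequality (3) is automatic for the identity. For every other $\pi$ we have $2^{-|\pi|}-(2/5)^{|\pi|}\ge2^{-r}/5$. By Chebyshev's inequality, (3) fails for some $\pi$ with probability at most $r!\cdot50r4^r\delta$. This is less than $1$ when $j_0$ is large. ∎

*Proof of Proposition 4.* Order the sites uniformly at random, and cut the first $sN$ of them into $N$ consecutive blocks of size $s$. For each block $\Gamma$ put $V_\Gamma=\prod_{i\in\Gamma}V_i$ and

$$U_\Gamma=|V_\Gamma|^{-1/2}\sum_{\chi\in V_\Gamma}g_{\Gamma,\chi}\,\chi,$$

where the $g_{\Gamma,\chi}$ are independent standard complex Gaussians. Let $F$ be $\prod_\Gamma U_\Gamma$ multiplied by one character from $V_i$ for each unused site $i$. Define

$$\gamma(y)=\log\big(1+\min(y,4)\big),\qquad\Omega=\Big\{z\in G:\sum_\Gamma\gamma\big(|U_\Gamma(z)|^2\big)\ge0.9N\Big\}.$$

*Step 1: the mass lies in $\Omega$.* For fixed $z$, the variables $|U_\Gamma(z)|^2$ are independent with density $e^{-y}$. Weighting by their product $|F(z)|^2$ turns them into independent variables $Y_\Gamma$ with density $ye^{-y}$. Since $\mathbb P(Y_\Gamma>y)=(1+y)e^{-y}$,

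$$\mathbb E\gamma(Y_\Gamma)=\int_0^4e^{-y}\,dy>0.98.$$

Chebyshev's inequality gives $\mathbb E\big[|F(z)|^21_{z\notin\Omega}\big]\le C_2/N$, with $C_2$ absolute. Hence $Z_0=\int_{G\setminus\Omega}|F|^2d\nu$ satisfies $\mathbb EZ_0\le C_2/N$.

*Step 2: a generic tuple is unlikely to lie in $\Omega$.* Fix a generic tuple and its set $I$. Call a sequence $\Gamma$ of $s$ sites, with repetitions allowed, *good* if at least $s/2$ of its entries lie in $I$. Put

$$\Psi(\Gamma)=\sum_\pi\prod_{i\in\Gamma}\kappa_i(\pi)\quad\text{if $\Gamma$ is good},\qquad\Psi(\Gamma)=1\quad\text{otherwise}.$$

Since $m\le2sN$, at most $0.02N$ blocks are not good. Also $\gamma\le\log5<2$. So if all the $z^j$ lie in $\Omega$, then

$$\prod_{\Gamma\text{ good}}\ \prod_{j=1}^r\big(1+|U_\Gamma(z^j)|^2\big)\ge e^{0.86rN}.\tag{5}$$

Condition on the blocks. By (2), $|\mathbb E\,U_\Gamma(z)\overline{U_\Gamma(z')}|\le\prod_{i\in\Gamma}\kappa(z_i,z'_i)$. Expand the inner product in (5) into $2^r$ terms. By Wick's formula, the expectation of each term is the permanent of a covariance matrix. For good $\Gamma$ this permanent is at most $\Psi(\Gamma)$. Thus the left side of (5) has conditional expectation at most $2^{rN}\prod_\Gamma\Psi(\Gamma)$.

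Suppose for a moment that the entries of $\Gamma$ are independent uniform sites. Condition on which positions lie in $I$, and use (3) and $2^{-s/2}\le r^{-2}$. This gives

$$\mathbb E\Psi(\Gamma)\le\sum_\pi2^{-s|\pi|/2}=\prod_{j=1}^{r-1}\big(1+j2^{-s/2}\big)\le e.$$

The law of the first $sN$ entries of a random ordering is at most $m^m/m!\le e^m$ times the law of independent uniform sites. Therefore $\mathbb E\prod_\Gamma\Psi(\Gamma)\le e^{m+N}$. Since $2s+1\le0.06r$, Markov's inequality gives

$$\mathbb P(z^1,\dots,z^r\in\Omega)\le e^{-0.86rN}\,2^{rN}e^{(2s+1)N}\le e^{-rN/10}.$$

*Step 3: conclusion.* The codes in $\mathscr S$ contain at most $e^{rN/50}$ tuples in total. Let $\mathcal A$ be the event that $|S\cap\Omega|\le M$ for all $S\in\mathscr S$. Subsets of codes are codes, so Lemma 5 and Step 2 give $\mathbb P(\mathcal A^c)\le e^{-0.08rN}$.

Put

$$Z=\frac1{|G|}\sum_z|F(z)|^2=\prod_\Gamma\Big(\frac1{|V_\Gamma|}\sum_\chi|g_{\Gamma,\chi}|^2\Big).$$

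Then $\mathbb EZ=1$ and $\mathbb EZ^2\le2^N$. By Cauchy–Schwarz, $\mathbb E[Z1_{\mathcal A}]\ge1-2^{N/2}e^{-0.04rN}\ge1/2$. Hence $\mathbb E\big[(3C_2Z/N-Z_0)1_{\mathcal A}\big]>0$. Some outcome in $\mathcal A$ therefore has $Z_0<3C_2Z/N$, and in particular $F\ne0$. ∎

## 3. Number fields and parameters

The next lemma is an instance of the method of [HMR].

**Lemma 6.** *There is an absolute constant $\Delta>10$ with the following property. For every finite set $\mathcal P$ of primes and every $k=2^j\ge2$, there is a totally real field $K$ of degree $k$ and discriminant $\Delta^k$ in which every prime ideal above $p\in\mathcal P$ has residue degree at most $8\log_2p$.*

*Proof.* Let $q_1,\dots,q_{12}$ be distinct primes congruent to $1$ modulo $4$. Put $\Delta=\sqrt{q_1\cdots q_{12}}$ and $K_0=\mathbb Q(\Delta)$. Let $\mathcal G$ be the Galois group of the maximal totally real unramified pro-$2$ extension of $K_0$. This extension contains every $\sqrt{q_i}$, so $\mathcal G$ has generator rank $g\ge11$. We use two standard theorems (see [NSW, HMR]).

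* By Shafarevich's bound, the relation rank of $\mathcal G$ is at most $g+2$, where $2$ is the $2$-rank of the unit group of $K_0$.
* By the Golod–Shafarevich–Vinberg criterion, a pro-$2$ group with $g$ generators and relations of Zassenhaus depths at least $w_i\ge2$ is infinite if $1-gt+\sum_it^{w_i}<0$ for some $t\in(0,1)$.

For $p\in\mathcal P$, let $w_p$ be the power of $2$ in $[2\log_2p,4\log_2p)$. For each of the at most two primes of $K_0$ above $p$, impose the relation $\mathrm{Frob}^{w_p}=1$, which has depth at least $w_p$. At $t=1/2$ the expression in the criterion is at most

$$1-\frac g2+\frac{g+2}4+2\sum_pp^{-2}<\frac52-\frac g4<0.$$

The quotient is therefore an infinite pro-$2$ group, and it has an open normal subgroup of index $k/2$. Let $K$ be the fixed field. It is unramified over $K_0$, so its discriminant is $\Delta^k$. Its residue degrees above $p$ are at most $2w_p$. ∎

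**Conventions.** From now on $d$ is fixed and exceeds a large absolute constant, and $T$ is an integer tending to infinity. The symbols $\lesssim$, $O(\cdot)$ and $o(1)$ may depend on $d$ and $\Sigma$. Implied constants never depend on $T$ or on the field.

Put $X=d^2$, which we may assume exceeds $\Delta^{10}$. Let $p_1,\dots,p_d$ be the first $d$ primes greater than $\Delta^2$. Then $100<p_l\le X$. Take $K$ from Lemma 6 for these primes. They are unramified in $K$.

The *sites* are the prime ideals $\mathfrak p$ of $K$ above $p_1,\dots,p_d$. There are $m\ge dk/(16\log_2d)$ of them. The sizes of their residue fields $\mathbb F_{\mathfrak p}$ are bounded in terms of $d$ alone.

We will apply Proposition 4 with $r=d$ and $G_{\mathfrak p}=\mathbb F_{\mathfrak p}^2$. Thus $M\lesssim1$, and $N\ge c\,dk/(\log d)^2$ for an absolute $c>0$. Choose the power of two $k$ so that

$$1000\log T\le\frac{c\,dk}{(\log d)^2}<2000\log T,$$

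and put

$$P=X^k,\qquad L=2^{-k}T.$$

Then $k\to\infty$, and for an absolute constant $C_3$,

$$N\ge1000\log T,\qquad P\le T^{C_3(\log d)^3/d}\le T^{1/20},\qquad L\ge T/P.\tag{6}$$

Embed $K$ in $\mathbb R^k$ by its real embeddings $\sigma_1,\dots,\sigma_k$, so that $a\cdot b=\operatorname{Tr}(ab)$. Write $\sigma=\sigma_1$, and let $\mathbf e_1$ be the first coordinate vector. The ring of integers $\mathcal O$ is a lattice of covolume $\Delta^{k/2}$. Its nonzero elements have norm at least $1$ in absolute value. Hence $\mathcal O$ is $1$-separated in $\ell^\infty$, and

$$\#\{b\in\mathcal O:\|b\|_\infty\le Y\}\le(2Y+1)^k.\tag{7}$$

The dual lattice $\mathcal O^*$ is the inverse different. It contains $\mathcal O$ with index $\Delta^k$, and its nonzero elements have norm at least $\Delta^{-k}$ in absolute value. For $p\in\{p_1,\dots,p_d\}$ this index is prime to $p$, so we may identify

$$A_p:=\mathcal O^*/p\mathcal O^*=\mathcal O/p\mathcal O=\prod_{\mathfrak p\mid p}\mathbb F_{\mathfrak p}.$$

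The pairing $e(b\cdot\alpha/p)$ on $A_p$ is the product of the standard additive pairings of these fields.

Our set of times is

$$\mathcal T=\{\beta\in\mathcal O:\ |\sigma(\beta)|\le T,\ \ |\sigma_j(\beta)|\le X^{-4}\text{ for }j\ge2\}.$$

Some translate of the box with half these side lengths contains at least $TX^{-4(k-1)}\Delta^{-k/2}$ lattice points. Their differences lie in $\mathcal T$. Also, for distinct $\beta,\beta'\in\mathcal T$,

$$1\le|\operatorname{Norm}(\beta-\beta')|\le|\sigma(\beta)-\sigma(\beta')|\le2T.$$

It follows that the numbers $\sigma(\beta)$ are $1$-separated and that

$$T/P^5\le|\mathcal T|\le2T+1\le e^{N/100}.\tag{8}$$

Finally $m\ge sN\ge44000\log T$, so

$$\text{distinct }\beta,\beta'\in\mathcal T\text{ are congruent at no more than }\log_2(2T)\le10^{-4}m\text{ sites}.\tag{9}$$

## 4. Encoding a finite ring in the real line

For $y\in\mathbb R^k$ put $\langle y\rangle=\prod_j(1+X|y_j|)$. Then

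$$\langle y+y'\rangle\le\langle y\rangle\langle y'\rangle,\qquad\langle a\rangle\ge(X/\Delta)^k\ge P^{0.9}\quad(0\ne a\in\mathcal O^*).\tag{10}$$

In particular, the cubes of side $1/X$ centred at points of $\mathcal O^*$ are disjoint. Comparing a sum with an integral over these cubes gives

$$\sum_{a\in\mathcal O^*}\langle y-a\rangle^{-2}\le(9/4)^kX^k\int_{\mathbb R^k}\langle y'\rangle^{-2}dy'\le5^k.\tag{11}$$

Say that a real number $y$ has *label* $a\in\mathcal O^*$ if $\langle\lfloor y\rfloor\mathbf e_1-a\rangle\le P^{1/3}$. By (10), a number has at most one label. For $\alpha\in A_p$, let $I_\alpha$ be the set of $y\in[-T,T)$ having a label in the class $\alpha$. For each $p$ the sets $I_\alpha$ are disjoint, and each is a union of intervals $[j,j+1)$ with $j\in\mathbb Z$. For a tuple $\alpha=(\alpha_j)$ write $I_\alpha=\prod_jI_{\alpha_j}$.

Fix $\phi\in C_c^\infty(-1,1)$ with $0\le\phi\le1=\phi(0)$. Fix a Schwartz function $\eta$ with $\|\eta\|_2=1$, with $\operatorname{supp}\hat\eta\subset[-1,1]$, and with no zeros on $[-2,2]$. Put $\eta_L(y)=L^{-1/2}\eta(y/L)$.

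For $p\in\{p_1,\dots,p_d\}$ and $\theta\in\mathbb R^k$ with $\|\theta\|_\infty\le X^{-4}$, define

$$\Phi_\theta(\xi)=\prod_{j=1}^k\phi(\xi_j/X^2)\,e(\theta_j\xi_j^2/p),\qquad\lambda=\|\Phi_0\|_{\ell^2(\mathcal O)}\ge1.$$

For $F:A_p\to\mathbb C$ let $\hat F(b)=\sum_\alpha F(\alpha)e(-b\cdot\alpha/p)$, and set

$$J_{p,\theta}F(y)=\lambda^{-1}\eta_L(y)\sum_{b\in\mathcal O}\hat F(b)\,\Phi_\theta(b)\,e\big(y\sigma(b)/p\big).\tag{12}$$

By (7), the sum has at most $P^3$ terms. By the norm bound, its frequencies are separated by at least $(2X^2)^{1-k}/p\ge P^{-3}>2/L$. So the terms of (12) have disjoint Fourier supports.

**Lemma 7.** *Let $J$ be a tensor product of at most $2d$ operators $J_{p,\theta}$. Let $F$ be a function on the corresponding product of rings with $\|F\|_{\ell^2}=1$, and let $\Omega$ be a subset of that product. Uniformly in all these choices,*

$$\|JF\|_2^2=1+o(1),\qquad\int_{\bigcup_{\alpha\in\Omega}I_\alpha}|JF|^2=\sum_{\alpha\in\Omega}|F(\alpha)|^2+o(1).$$

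*Proof.* Consider one factor. It sends the indicator function of $\alpha\in A_p$ to

$$\psi_\alpha(y)=\lambda^{-1}\eta_L(y)D(y\mathbf e_1-\alpha),\qquad D(z)=\sum_{b\in\mathcal O}\Phi_\theta(b)e(b\cdot z/p).$$

Disjointness of the Fourier supports gives $\|\psi_\alpha\|_2=1$.

The functions $\phi(\xi)e(t\xi^2)$ with $|t|\le1$ are uniformly smooth, and $X^2/p\ge X$. Poisson summation therefore gives, with $C_0$ absolute,

$$|D(z)|\le(C_0X^2)^k\sum_{a\in\mathcal O^*}\langle z-pa\rangle^{-22}.$$

Suppose $y\in[-T,T)\setminus I_\alpha$. Every $a$ in the class $\alpha$ then satisfies $\langle y\mathbf e_1-a\rangle\ge P^{1/3}/(1+X)\ge P^{1/4}$. We may assume $X\ge5C_0$, so (11) gives

$$|D(y\mathbf e_1-\alpha)|\le(5C_0)^kP^2P^{-5}\le P^{-2}.$$

Outside $[-T,T)$ we use $|D|\le P^3$. Since $P$ is a fixed power of $2^k$ and $\eta$ is Schwartz,

$$\|\eta_L\|_{L^2(|y|\ge T)}=\|\eta\|_{L^2(|y|\ge2^k)}\le P^{-5}$$

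for large $k$. Altogether $\|\psi_\alpha\|_{L^2(\mathbb R\setminus I_\alpha)}\le2P^{-2}$.

Let $\psi^0_\alpha$ be $\psi_\alpha1_{I_\alpha}$ normalized in $L^2$. These functions are orthonormal, and $\|\psi_\alpha-\psi_\alpha^0\|_2\le4P^{-2}$. There are $p^k\le P$ classes. Hence $J_{p,\theta}$ is within $4P^{-3/2}$, in operator norm, of the isometry $F\mapsto\sum_\alpha F(\alpha)\psi^0_\alpha$.

It follows that $J$ is within $o(1)$ of a tensor product of such isometries. For that product both assertions hold exactly. ∎

## 5. The two constructions

Put $A=\prod_{l\le d}A_{p_l}$ and $G=A\times A=\prod_{\mathfrak p}\mathbb F_{\mathfrak p}^2$. We regard elements of $\mathcal O$ as elements of $A$ by reduction.

### 5.1. Paraboloids

**Proposition 8.** *Let $q(\xi)=\sum_{l\le d}\varsigma_l\xi_l^2$ with $\varsigma_l=\pm1$. There are a nonzero Schwartz function $H$ on $\mathbb R^{d+1}$ and a set $W\subset B_{O(T)}$ such that:*

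*(a) $\hat H$ is supported where $|\xi|\lesssim1$ and $|\tau-q(\xi)|\lesssim1/L$;*

*(b) $\int_W|H|^2\gtrsim P^{-5}\|H\|_2^2$;*

*(c) $|\{t:(x+tv,t)\in W\}|\lesssim1$ for all $x,v\in\mathbb R^d$.*

*Proof.* We work in the coordinates $y_l=\sqrt{p_l}\,x_l$.

*The finite problem.* For $\mathfrak p\mid p_l$, let $V_{\mathfrak p}$ consist of the characters of $\mathbb F_{\mathfrak p}^2$ indexed by the points $(b,\varsigma_lb^2)$, $b\in\mathbb F_{\mathfrak p}$. The Gauss sum bound gives (2).

For $y,v\in\mathbb R^d$ put

$$S_{y,v}=\{(\alpha,\beta)\in A\times\mathcal T:\ y+\sigma(\beta)v\in I_\alpha\}\subset G.$$

Each $\beta$ occurs at most once. By (8) and (9), $S_{y,v}$ is a code of size at most $e^{N/100}$.

This code is determined by the signs of the numbers $y_l+\sigma(\beta)v_l-j$, where $l\le d$, $\beta\in\mathcal T$ and $j\in\mathbb Z\cap[-T,T]$. For each $l$ we have an arrangement of at most $(2T+1)^2$ lines in the $(y_l,v_l)$-plane. It has at most $2(2T+1)^4+1\le T^5$ faces of all dimensions. So there are at most $T^{5d}\le e^{dN/100}$ distinct codes.

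Apply Proposition 4 with $\nu$ uniform on $A\times\mathcal T$. We obtain $\Omega$ and

$$F(\alpha,\beta)=\sum_{b\in A}f(b)\prod_{l\le d}e\Big(\frac{b_l\cdot\alpha_l+\varsigma_l\,b_l^2\cdot\beta_l}{p_l}\Big).$$

By Parseval, $\sum_\alpha|F(\alpha,\beta)|^2$ is independent of $\beta$. Normalize it to be $1$. Then

$$\frac1{|\mathcal T|}\sum_{\beta\in\mathcal T}\ \sum_{\alpha:(\alpha,\beta)\in\Omega}|F(\alpha,\beta)|^2=1-o(1).\tag{13}$$

*The set.* Define

$$W=\bigcup_{\beta\in\mathcal T}\ \bigcup_{\alpha:(\alpha,\beta)\in\Omega}I_\alpha\times\big[\sigma(\beta),\sigma(\beta)+X^{-4}\big].$$

The time intervals for different $\beta$ are disjoint. Property (c) follows from

$$|\{t:(y+tv,t)\in W\}|=\int_0^{X^{-4}}|S_{y+\zeta v,v}\cap\Omega|\,d\zeta\le M.$$

*The function.* Put

$$u(y,t)=|A|\lambda^{-d}\sum_{b\in\mathcal O^d}f(b)\prod_{l\le d}\eta_L(y_l)\Phi_0(b_l)\,e\Big(\frac{y_l\sigma(b_l)+\varsigma_lt\,\sigma(b_l)^2}{p_l}\Big),$$

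and $H=\eta(t/T)u$. In the variables $(x,t)$, the exponentials have frequencies $(\xi,q(\xi))$ with $\xi_l=\sigma(b_l)/\sqrt{p_l}=O(1)$. This proves (a).

Suppose that $t\in[\sigma(\beta),\sigma(\beta)+X^{-4}]$ with $\beta\in\mathcal T$. Then $\theta=t\mathbf e_1-\beta$ satisfies $\|\theta\|_\infty\le X^{-4}$, and

$$t\,\sigma(b_l)^2=b_l^2\cdot\beta+\sum_j\theta_j\sigma_j(b_l)^2.$$

Comparison with (12) gives

$$u(\cdot,t)=\Big(\bigotimes_{l\le d}J_{p_l,\varsigma_l\theta}\Big)F(\cdot,\beta).$$

By Lemma 7, (13) and (8), $\int_W|H|^2\gtrsim|\mathcal T|\ge T/P^5$.

The terms of $u(\cdot,t)$ have disjoint Fourier supports, so $\|u(\cdot,t)\|_2$ is independent of $t$. By Lemma 7 it equals $1+o(1)$. Hence $\|H\|_2^2\lesssim T$, which proves (b). ∎

### 5.2. Spheres

**Proposition 9.** *Let $n\in\{2d+1,2d+2\}$. There are a finite set $\Xi\subset S^{n-1}$ on which $\xi_n\gtrsim1$, a nonzero Schwartz function $H$ on $\mathbb R^n$, and a set $W\subset B_{O(T)}$ such that:*

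*(a) $\hat H$ is supported within distance $O(1/L)$ of $\Xi$;*

*(b) $\int_W|H|^2\gtrsim P^{-6}\|H\|_2^2$;*

*(c) for each fixed $C'$ and all large $T$, we have $|\{t:x+t\omega\in W\}|\lesssim P^5$ whenever $x,\omega\in\mathbb R^n$ and $\operatorname{dist}(\omega,\Xi)\le C'/L$.*

*Proof.* It suffices to do this on a sphere of some radius $1\le\rho\lesssim1$ and then dilate. Put $p_{l+d}=p_l$, so that $G=\prod_{j\le2d}A_{p_j}$. Write $y_j=\sqrt{p_j}\,x_j$ for $j\le2d$.

*The finite problem.* Let $V_{\mathfrak p}$ be indexed by the circle $\{(b,b'):b^2+b'^2=1\}\subset\mathbb F_{\mathfrak p}^2$. This circle has at least $|\mathbb F_{\mathfrak p}|-1$ points. By Weil's bound for Kloosterman sums, every nontrivial additive character sum over it has modulus at most $2|\mathbb F_{\mathfrak p}|^{1/2}$ (see [IR]). Since $|\mathbb F_{\mathfrak p}|>100$, (2) holds.

Let $V=\{b\in G:b_l^2+b_{l+d}^2=1\text{ for all }l\le d\}$, and consider the sets

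$$S_{\alpha,b}=\{\alpha+\beta b:\beta\in\mathcal T\}\qquad(\alpha\in G,\ b\in V).$$

An element of $V$ is nonzero at every site. By (9), each $S_{\alpha,b}$ is therefore a code with exactly $|\mathcal T|$ elements. There are at most $|G|^2\le P^{4d}\le e^{dN/100}$ of these codes. Apply Proposition 4 with $\nu$ uniform on $G$, and normalize $\|F\|_{\ell^2}=1$.

*The set and the function.* Put

$$H_*(x)=e(x_n)\prod_{j>2d}\eta_L(x_j)\cdot\Big(\bigotimes_{j\le2d}J_{p_j,0}\Big)F(y),$$

$$W=\Big\{x:\ y\in\bigcup_{\alpha\in\Omega}I_\alpha,\ \ |x_j|\le T\text{ for }j>2d\Big\}.$$

By Lemma 7, $\int_W|H_*|^2=(1-o(1))\|H_*\|_2^2$.

The terms of $H_*$ are indexed by $b\in\mathcal O^{2d}$ with $\|b_j\|_\infty\le X^2$ whose reduction lies in $V$. They have disjoint Fourier supports, lying within $O(1/L)$ of the points

$$\xi(b)=\Big(\frac{\sigma(b_1)}{\sqrt{p_1}},\dots,\frac{\sigma(b_{2d})}{\sqrt{p_{2d}}},0,1\Big).$$

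The entry $0$ is omitted if $n=2d+1$. We have

$$|\xi(b)|^2=1+\sum_{l\le d}\frac1{p_l}+\sigma(E(b)),\qquad E(b)=\sum_{l\le d}\frac{b_l^2+b_{l+d}^2-1}{p_l}\in\mathcal O.$$

Since $\|E(b)\|_\infty\le X^5$, (7) shows that $E(b)$ takes at most $P^6$ values. Split $H_*=\sum_EH_E$ accordingly. The pieces are orthogonal in $L^2(\mathbb R^n)$, and $|H_*|^2\le P^6\sum_E|H_E|^2$. So some nonzero piece $H=H_E$ satisfies (b). The corresponding points $\xi(b)$ form a set $\Xi$ on one sphere of radius $1\le\rho\lesssim1$, and (a) holds.

*Lines.* Let $\omega=\xi(b)+O(1/L)$ with $\xi(b)\in\Xi$. We claim that for every $x$,

$$\#\{\beta\in\mathcal T:x+\sigma(\beta)\omega\in W\}\le M.\tag{14}$$

Take $\beta,\beta'$ in this set and fix $j\le2d$. Let $y,y'$ be the $y_j$-coordinates of the two points, and let $a,a'$ be their labels. Consider

$$z=(\lfloor y\rfloor-\lfloor y'\rfloor)\mathbf e_1-(\beta-\beta')b_j\in\mathbb R^k.$$

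Its first coordinate is $O(T/L)=O(2^k)$, and the others are at most $2X^{-2}$ in modulus. Hence $\langle z\rangle\lesssim4^k$, so $\langle z\rangle\le P^{0.1}$ for large $T$. It follows that

$$\langle a-a'-(\beta-\beta')b_j\rangle\le P^{2/3+0.1}<P^{0.9}.$$

By (10), $a-a'=(\beta-\beta')b_j$. Thus the label classes of the points counted in (14) are distinct elements of a single set $S_{\alpha,b}\cap\Omega$. This proves (14).

Finally, since $|\omega|\gtrsim1$ and $W\subset B_{O(T)}$,

$$|\mathcal T|\cdot|\{t:x+t\omega\in W\}|=\int_{\mathbb R}\#\{\beta\in\mathcal T:x+(t+\sigma(\beta))\omega\in W\}\,dt\lesssim T.$$

Now (c) follows from (8). ∎

## 6. Proofs of the theorems

On a graph $\tau=h(\xi)$ with bounded gradient we may use the operator

$$\mathcal E_hg(x,t)=\int g(\xi)e(x\cdot\xi+th(\xi))\,d\xi$$

in place of $\mathcal E$. This changes all quantities by bounded factors.

**Lemma 10.** *Let $Y$ be compact, and let $H\ne0$ be a Schwartz function with $\hat H$ supported in $\{\xi\in Y,\ |\tau-h(\xi)|\le\delta\}$. If $\int_W|H|^2\ge\mu\|H\|_2^2$, then some nonzero $g$ supported in $Y$ satisfies*

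$$\int_W|\mathcal E_hg|^2\ge\frac\mu{2\delta}\|g\|_2^2.$$

*Proof.* Put $g_\zeta(\xi)=\hat H(\xi,h(\xi)+\zeta)$. Then $H=\int_{-\delta}^\delta e(t\zeta)\mathcal E_hg_\zeta\,d\zeta$. By Plancherel and Cauchy–Schwarz,

$$\mu\int_{-\delta}^\delta\|g_\zeta\|_2^2\,d\zeta\le\int_W|H|^2\le2\delta\int_{-\delta}^\delta\int_W|\mathcal E_hg_\zeta|^2\,d\zeta.$$

So some nonzero $g_\zeta$ has the required property. ∎

In each proof below, the weight is the indicator function of the set constructed. Given $R$, we choose $T$ so that the stated bound on the radius of this set is at most $R$ and comparable to $R$.

### Proof of Theorem 1

For the paraboloid, take $d=n-1$ and all $\varsigma_l=1$ in Proposition 8. A parabolic rescaling by a factor depending only on $d$ puts the spatial frequencies in $[-1,1]^d$. Lemma 10 gives $g$ with

$$\int_W|\mathcal Eg|^2\gtrsim LP^{-5}\|g\|_2^2\ge TP^{-6}\|g\|_2^2.$$

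Every line $t\mapsto(x+tv,t)$ spends time $O(1)$ in $W$. Since $T\approx R$, (6) gives the second assertion. Normal lines have bounded slope, so the first assertion follows too.

For the sphere, take $d=\lfloor(n-1)/2\rfloor$ in Proposition 9. Near $\Xi$ the sphere is a graph with bounded gradient. Lemma 10 gives $g$, supported within $O(1/L)$ of $\Xi$, with $\int_W|\mathcal Eg|^2\gtrsim LP^{-6}\|g\|_2^2$. The normal at $\omega\in S^{n-1}$ is $\omega$ itself. By Proposition 9(c),

$$\mathcal N_\Sigma(R)\gtrsim LP^{-11}\ge TP^{-12}.$$

Now apply (6). ∎

### Proof of Theorem 2

We use the following theorem of Dol'nikov and Karasev [DK, Theorems 1 and 4]. Its even case is the Gromov–Milman conjecture, and its odd case goes back to Birch.

> For all $j$ and $n_0$, every real homogeneous polynomial of degree $j$ on a Euclidean space of sufficiently large dimension restricts, on some $n_0$-dimensional subspace, to a multiple of $|\xi|^j$ if $j$ is even, and to zero if $j$ is odd.

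We may assume $\varepsilon<1$. Choose an integer $D\ge2$ with $2/(D-1)<\varepsilon/2$. Choose $d$ so large that (6) gives $P^{12}\le T^{\varepsilon/4}$, and put $n_0=2d+1$.

Write $\Sigma$ locally as the graph of $h$, with $h(0)=0$ and $\nabla h(0)=0$. The Hessian at $0$ is definite on a subspace of dimension at least $\varrho(\varepsilon)/2$. Inside this subspace, apply the quoted theorem successively to the Taylor terms of degrees $2,\dots,D$. If $\varrho(\varepsilon)$ is large enough, we obtain orthonormal coordinates $\xi=(\xi',\xi'')$ with $\xi'\in\mathbb R^{n_0}$ such that

$$h(\xi',0)=\varphi(|\xi'|^2)+O(|\xi'|^{D+1}).$$

Here $\varphi$ is a polynomial with $\varphi'(0)\ne0$, and the gradient of the error is $O(|\xi'|^D)$.

Take $\Xi,H,W$ from Proposition 9 in $\mathbb R^{n_0}$, and put $\vartheta=T^{-1/(D-1)}$. Suppose that $\xi=(\vartheta\xi_0,0)+O(\vartheta/L)$ with $\xi_0\in\Xi$. Since $\vartheta^{D-1}\le1/L$ and $|\nabla h(\xi)|\lesssim|\xi|$,

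$$h(\xi)=\varphi(\vartheta^2)+O(\vartheta^2/L),\qquad\nabla_{\xi'}h(\xi)=2\vartheta\varphi'(\vartheta^2)\big(\xi_0+O(1/L)\big).\tag{15}$$

Define

$$\tilde H(x',x'',t)=H(\vartheta x')\,\eta(\vartheta^2t/T)\,e\big(t\varphi(\vartheta^2)\big)\prod_j\eta(\vartheta x''_j/T),$$

$$\tilde W=\{\vartheta x'\in W,\ \|x''\|_\infty\le T/\vartheta,\ |t|\le T/\vartheta^2\}.$$

By (15), Lemma 10 applies with $\delta\lesssim\vartheta^2/L$ and $\mu\gtrsim P^{-6}$. It gives $g$, supported where (15) holds, with

$$\int_{\tilde W}|\mathcal E_hg|^2\gtrsim\vartheta^{-2}LP^{-6}\|g\|_2^2.$$

Consider a normal line $t\mapsto(x-t\nabla h(\xi),t)$ with $\xi\in\operatorname{supp}g$. Along it, $\vartheta x'$ moves with velocity $-2\vartheta^2\varphi'(\vartheta^2)\omega$, where $\operatorname{dist}(\omega,\Xi)\lesssim1/L$. By Proposition 9(c), the line meets $\tilde W$ in length $O(\vartheta^{-2}P^5)$.

Therefore

$$\mathcal N_\Sigma(R)\gtrsim TP^{-12}\ge T^{1-\varepsilon/4},\qquad R\approx T/\vartheta^2\le T^{1+\varepsilon/2}.$$

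Since $(1-\varepsilon/4)/(1+\varepsilon/2)>1-\varepsilon$, the theorem follows. ∎

### Proof of Theorem 3

A fixed affine change of frequency variables alters $R$ and $\mathcal C_\Sigma$ only by bounded factors. So we may assume that $\Sigma$ contains a graph

$$h(\xi',\xi'')=q(\xi')+O(|\xi|^3),\qquad q(\xi')=\sum_{l\le d}\varsigma_l\xi_l^2.$$

We rescale parabolically, as in [CFKOZZ]. Take $H,W$ from Proposition 8 and put

$$\tilde H=H(x'/T,t/T^2)\prod_j\eta(x_j''/T),\qquad\tilde W=\{(x'/T,t/T^2)\in W,\ \|x''\|_\infty\le T\}.$$

On the Fourier support of $\tilde H$ we have $|\xi|\lesssim1/T$, and hence

$$|\tau-h(\xi)|\lesssim L^{-1}T^{-2}+T^{-3}\lesssim L^{-1}T^{-2}.$$

Lemma 10 gives $g$ with $\int_{\tilde W}|\mathcal E_hg|^2\gtrsim T^2LP^{-5}\|g\|_2^2$.

On $\tilde W$ we have $|x|\lesssim T^2$ and $|t|\lesssim T^3$. A line with direction $(v,1)$, $|v|\le1$, meets $\tilde W$ in length $O(T^2)$. This follows from Proposition 8(c), which holds for every velocity. On any other line, arclength is comparable to the length of the projection to the $x$-variables. So such a line also meets $\tilde W$ in length $O(T^2)$.

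Thus $\mathcal C_\Sigma(R)\gtrsim LP^{-5}\ge TP^{-6}$ with $R\approx T^3$, and (6) completes the proof. ∎

## References

[A+] N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang, M. Matchett Wood, *Remarks on the disproof of the unit distance conjecture*, arXiv:2605.20695.

[AEL] N. Alon, J. Edmonds, M. Luby, *Linear time erasure codes with nearly optimal recovery*, Proc. FOCS 1995.

[BKNO] J. Bennett, V. Kovač, S. Nakamura, I. Oliveira, *Rectangles, triangles and Schrödinger waves*, arXiv:2606.30178.

[Ca] H. Cairo, *A counterexample to the Mizohata–Takeuchi conjecture*, arXiv:2502.06137.

[CFKOZZ] H. Cairo, I. Gottlieb Fenves, V. Kovač, I. Oliveira, D. Zakharov, R. Zhang, *Power loss for the local Mizohata–Takeuchi estimate on smooth hypersurfaces*, arXiv:2611.22465.

[CIW] A. Carbery, M. Iliopoulou, H. Wang, *Some sharp inequalities of Mizohata–Takeuchi-type*, Rev. Mat. Iberoam. 40 (2024), 1387–1418.

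[CZ] H. Cairo, R. Zhang, *Power loss for the Mizohata–Takeuchi conjecture on $C^k$ convex hypersurfaces*, arXiv:2512.08064.

[DK] V. L. Dol'nikov, R. N. Karasev, *Dvoretzky type theorems for multivariate polynomials and sections of convex bodies*, Geom. Funct. Anal. 21 (2011); arXiv:1009.0392.

[Fe] I. Gottlieb Fenves, *Cusp excursions, lattice points on manifolds, and the Mizohata–Takeuchi conjecture*, arXiv:2606.27020.

[GKP] D. Gottesman, A. Kitaev, J. Preskill, *Encoding a qubit in an oscillator*, Phys. Rev. A 64 (2001), 012310.

[HMR] F. Hajir, C. Maire, R. Ramakrishna, *Cutting towers of number fields*, Ann. Math. Québec 45 (2021), 321–345.

[IR] A. Iosevich, M. Rudnev, *Erdős distance problem in vector spaces over finite fields*, Trans. Amer. Math. Soc. 359 (2007), 6127–6142.

[Mo] A. Montanari, *Estimating random variables from random sparse observations*, Eur. Trans. Telecommun. 19 (2008), 385–403.

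[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[RT] P. Raghavendra, N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, Proc. SODA 2012.
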